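\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bC}{\mathbf C}
\newcommand{\hA}{\widehat A}
\newcommand{\hP}{\widehat P}
\newcommand{\rr}{\mathsf r}
\newcommand{\sa}{\mathsf s}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\rv}{\rho^\vee}
\newcommand{\JD}{J\!D}
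\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\iw}{iw}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[DAHA-Jones polynomials and $G$-bundles]
{DAHA-Jones polynomials and modifications of $G$-bundles along plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a geometric formula for the DAHA-Jones polynomials of algebraic knots, for every reduced irreducible root system and every dominant weight, with one parameter $t$. The polynomial counts the Hecke modifications of the trivial $G$-bundle along the corresponding plane curve singularity over a finite field. Here $1/t$ is the size of the field, and $q$ records the instanton number. For a smooth curve, the same count gives the Macdonald polynomials of any root system as integrals over arcs in the affine Grassmannian. The automorphisms of DAHA come from blowing up the plane. In particular, the quantum group invariants of algebraic knots of types $A,D,E$, in all colors, are nonarchimedean volumes.
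\end{abstract}

\maketitle

{\tiny\centerline{{\bf MSC} (2020): 14H20, 14D24, 14J60, 20C08, 22E67, 33D52, 57K16}}

\tableofcontents

\setcounter{section}{-1}
\section{\sc Introduction}

Cherednik and Danilenko \cite{CD} attached a {\em DAHA-Jones polynomial\,} $\JD(b;q,t)$ to an iterated torus knot, a reduced root system $R$ and a dominant weight $b$. The definition uses only the double affine Hecke algebra and its automorphisms. Its input, however, is a sequence of {\em Newton pairs}, and they conjectured that in type $A$ the result describes moduli of sheaves on the plane curve singularity with these pairs. Two questions were left without even a conjectural answer. Why should DAHA be related to singularities? And what do the polynomials for other root systems count? Section 4.4 of \cite{CD} suggests that the answer should involve $G$-bundles, and should treat all weights without thickening the curve.

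We answer both questions. Let $G$ be the split adjoint group with {\em coroot\,} system $R$ over a finite field $\F$, let $h$ be its dual Coxeter number, and set $t=1/|\F|$. Let $C$ be a branch in the formal plane over $\F$. The modifications of the trivial $G$-bundle along $C$ of generic type $b$ form a locally compact space $\Gr_C^b$. It has a natural measure $\mu$, and each modification $\xi$ has an {\em instanton number\,} $c(\xi)$, a local second Chern number. Main Theorem \ref{MAIN} states that
\begin{equation}\label{intro}
\int_{\Gr_C^b}(qt^h)^{c(\xi)}\,d\mu(\xi)
\;=\;q^\bullet t^\bullet\,P_b(q^{-\rho_k})\,\JD(b;q,t),
\end{equation}
where $P_b$ is the Macdonald polynomial and $q^\bullet t^\bullet$ is an explicit monomial. This holds for all $R$, $b$ and $C$, in any characteristic.

\smallskip
The smooth case is already of interest. A modification along a smooth curve is an arc in the affine Grassmannian. If we record the center of this arc by its spherical function, then the integral becomes the {\em Macdonald polynomial\,} $P_b(X;q,t)$ itself, up to a power of $t$ (Theorem \ref{RULES}). At $q=0$ this is Macdonald's interpretation of the Hall-Littlewood polynomials \cite{Mac}.

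The same theorem explains the role of DAHA. Blowing down acts on our integrals by the automorphism $\tau_-$, and exchanging the two coordinate axes acts by the duality anti-involution. The formula defining $\JD$ is thus a transcription of the embedded resolution of $C$. Setting $q=t$, we obtain the Reshetikhin-Turaev invariants of algebraic knots for all simply-laced $R$ (Corollary \ref{RT}).

\smallskip
The earlier geometric results known to us are all for type $A$. Maulik \cite{Mau} proved the Oblomkov-Shende conjecture \cite{OS} on the HOMFLYPT polynomial, together with the colored version from \cite{DHS}, which uses thickened curves. Its refinement was conjectured in \cite{ORS}. The HOMFLYPT specialization of the DAHA superpolynomials is due to Morton and Samuelson \cite{MS}. Cherednik and Philipp \cite{CP1,CP2} proposed counting flags of modules over the singularity, and Kivinen and Tsai \cite{KT} computed the point counts of Jacobian factors. Recently Oblomkov \cite{O1,O2} expressed the counts of such modules in every rank, with colength, through elliptic Hall operators. This is the closest result to (\ref{intro}). Up to super-duality, it corresponds to type $A$ and the fundamental weights. See also \cite{C3}. We do not use these results.

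Some ingredients of our proof have a history. Induction on blow-ups is the strategy of \cite{Mau}, and it is used in \cite{O1,O2}. Kapranov \cite{K1} found DAHA in the harmonic analysis of groups over $2$-dimensional local fields; see also \cite{GK,CM,BKP}. In \cite{K2} he counted $G$-bundles on blow-ups via affine Eisenstein series. Proposition \ref{SMOOTH} is a case of the Gindikin-Karpelevich formula, cf.\ \cite{BFK}, and we prove it by the usual reduction to rank one. Different geometric constructions of the Macdonald polynomials of type $A$ are in \cite{BFS,Me}. The main new steps are the definition of the integral, the equidistribution Lemma \ref{EQUI}, and Proposition \ref{AXIS}.

\section{\sc DAHA and Macdonald polynomials}

\subsection{\bf Basic formulas}
Let $R$ be a reduced irreducible root system with Weyl group $W$, weight lattice $P$ and dominant cone $P_+$. Short roots have $(\al,\al)=2$, and $\vartheta$ is the highest short root. Put
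\[
\nu_\al=\tfrac12(\al,\al),\quad \al^\vee=\al/\nu_\al,\quad
\rv=\tfrac12\textstyle\sum_{\al>0}\al^\vee,\quad h=(\rv,\vartheta)+1.
\]
We will often use the identity
\begin{equation}\label{killing}
\textstyle\sum_{\al\in R}(\al^\vee,b)(\al^\vee,b')=2h\,(b,b').
\end{equation}

Throughout, the parameters $t_\nu$ of \cite{CD} are all equal to $t$. Thus $q^{(\rho_k,b)}=t^{(\rv,b)}$. We take $t$ to be a real number with $0<t<1$. Our scalars are Laurent series over $\R$ in fractional powers of $q$. Let $\cS$ be the algebra of $W$-invariant Laurent polynomials in $X_\la$ $(\la\in P)$, and let $m_b$ $(b\in P_+)$ be the orbit sums. For $f\in\cS$ and $b\in P_+$, we write
\[
f[b]=f(q^{-b-\rho_k}),\quad\text{i.e.\ we substitute }\
X_\la\mapsto q^{-(b,\la)}t^{-(\rv,\la)}.
\]
We also set
\[
\theta_b=q^{(b,b)/2}t^{(\rv,b)},\qquad \Pi_b=W(t)/W_b(t),
\]
where $W(t)$ and $W_b(t)$ are the Poincar\'e polynomials of $W$ and of the stabilizer of $b$.

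Let $P_b=m_b+\text{(lower terms)}$ be the Macdonald polynomial, and put $\hP_b=t^{(\rv,b)}P_b$. The following facts are from Chapter 3 of \cite{C1}.

{\sf Evaluation and duality.} One has
\begin{gather}
\hP_b[0]=\Pi_b\prod_{\al>0}\prod_{j=1}^{(\al^\vee,b)-1}
\frac{1-q^{\nu_\al j}\,t^{(\rv,\al)+1}}{1-q^{\nu_\al j}\,t^{(\rv,\al)}},\label{eval}\\
\hP_b[b']\,\hP_{b'}[0]=\hP_{b'}[b]\,\hP_b[0].\label{dual}
\end{gather}

{\sf Polynomial representation.} DAHA is generated by $X_\la$, $Y_\la$ and the nonaffine $T_i$. It acts on Laurent polynomials, and $f(Y)P_b=f[b]P_b$ for $f\in\cS$. Elements commuting with all nonaffine $T_i$ preserve $\cS$. The coinvariant $\{H\}_{ev}$ of an element $H$ is the value of $H(1)$ at $q^{-\rho_k}$. The form
\begin{equation}\label{pairing}
\langle f,f'\rangle=\{f(Y)f'(X)\}_{ev},\qquad
\langle f,\hP_b\rangle=f[b]\,\hP_b[0],
\end{equation}
is symmetric on $\cS$ by (\ref{dual}). It is nondegenerate because the points $q^{-b-\rho_k}$ are Zariski dense.

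{\sf Automorphisms.} The automorphisms $\tau_\pm$ fix the nonaffine $T_i$. They define an action of the braid group $B_3$, and they lift the matrices
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.
Here $\tau_+$ fixes all $X_\la$. For $\sigma=\tau_+\tau_-^{-1}\tau_+$ and $f\in\cS$,
\begin{equation}\label{sigma}
\sigma(f(X))=f(Y^{-1}),\qquad \sigma(f(Y))=f(X).
\end{equation}
In the polynomial representation, $\tau_-$ is conjugation by an operator $\dot\tau_-$ such that
\begin{equation}\label{taudot}
\dot\tau_-(P_b)=\theta_b^{-1}P_b.
\end{equation}
The anti-involution $\varphi$ exchanges $X_\la$ with $Y_\la^{-1}$. It preserves $\{\,\}_{ev}$, and $\varphi\tau_\pm\varphi=\tau_\mp$.

\subsection{\bf DAHA-Jones polynomials}
For coprime $\rr,\sa\ge0$, choose $\gamma\in B_3$ whose matrix has first column $(\rr,\sa)^{tr}$. For $f\in\cS$, let $f_{\rr,\sa}$ be the operator $\gamma(f(X))$ acting in $\cS$. Two choices of $\gamma$ differ on the right by powers of $\tau_+$ and $\sigma^4$. These fix $f(X)$, so the choice does not matter.

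\begin{lemma}\label{DAHA}
The operator $f_{1,0}$ is multiplication by $f$, and
\begin{equation}\label{rel}
f_{\rr,\sa+\rr}=\dot\tau_-\,f_{\rr,\sa}\,\dot\tau_-^{-1},\qquad
\langle f',f_{\rr,\sa}(f'')\rangle=\langle f'',f_{\sa,\rr}(f')\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Only the last relation needs an argument. Let $\psi$ be $\varphi$ composed with the diagram automorphism induced by $-w_0$. Then $\psi$ preserves $\{\,\}_{ev}$, exchanges $f(X)$ with $f(Y)$ for $f\in\cS$, and satisfies $\psi\tau_\pm\psi=\tau_\mp$. By (\ref{sigma}), we have $\psi\gamma(f(X))=(\psi\gamma\psi)\sigma^{-1}(f(X))$. The matrix of $(\psi\gamma\psi)\sigma^{-1}$ has first column $(\sa,\rr)^{tr}$. It remains to apply $\psi$ inside $\{f'(Y)\gamma(f(X))f''(X)\}_{ev}$.
\end{proof}

Given coprime positive pairs $(\rr_i,\sa_i)$ for $1\le i\le\ell$, put
\begin{equation}\label{JD}
f^{(\ell)}=P_b/P_b[0],\quad f^{(i-1)}=f^{(i)}_{\rr_i,\sa_i}(1),\quad
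\JD_{\vec\rr,\vec\sa}(b;q,t)=f^{(0)}[0].
\end{equation}
This is the definition in Theorem 2.1 of \cite{CD}. By that theorem, $\JD$ is a monomial times a polynomial in $q,t$. The corresponding knot is the iterated cable with parameters $(\mathsf a_i,\rr_i)$, where $\mathsf a_1=\sa_1$ and $\mathsf a_i=\mathsf a_{i-1}\rr_{i-1}\rr_i+\sa_i$. Its framing by the last torus is
\begin{equation}\label{framing}
\mathsf a_\ell\rr_\ell=\textstyle\sum_{i=1}^\ell\rr_i\sa_id_i^2,
\qquad d_i=\rr_{i+1}\cdots\rr_\ell.
\end{equation}

\section{\sc Modifications along plane curves}

\subsection{\bf Branches and Newton pairs}\label{sec:newton}
From now on $\F$ is a finite field, $t=1/|\F|$, and $A=\F[[x,y]]$. A {\em branch\,} $C$ is given by an irreducible $\varpi\in A$ such that the normalization $O$ of $A/\varpi$ is isomorphic to $\F[[z]]$. Let $K=\F((z))$, with valuation $v$. Let $\hA$ be the completion of the localization $A_{(\varpi)}$, a discrete valuation ring with residue field $K$. Each ring $\hA/\varpi^n$ is locally compact, and $A/\varpi^n$ is a compact open subring. Passing to the strict transform in a blow-up does not change $O$, $K$, $\hA$ or these topologies.

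We define the Newton pairs in a way that works in every characteristic. Choose coordinates $x,y$ that are nonzero on $C$, and write $v(x)=\rr_1d_1$, $v(y)=\sa_1d_1$ with $\rr_1,\sa_1$ coprime. Keep blowing up the point lying on the strict transform of $C$ as long as it is a crossing point of the total transform of $xy=0$. This is the Euclidean algorithm. At the end, the strict transform $C_1$ meets the last exceptional curve $E_1$ with multiplicity $d_1$. Choose coordinates $x_1,y_1$ at this point, nonzero on $C_1$, with $E_1=\{x_1=0\}$, and repeat. By embedded resolution we reach $d_\ell=1$. We call $(\rr_i,\sa_i)$ {\em Newton pairs\,} of $C$.

Suppose that $C$ is given by $y=x^{\sa_1/\rr_1}(c_1+x^{\sa_2/\rr_1\rr_2}(c_2+\cdots))$ and that the characteristic divides no $\rr_i$. Taking $x_1=x^{1/\rr_1}$ and $y_1=y/x_1^{\sa_1}-c_1$, and so on, we recover the pairs used in \cite{CD}.

\subsection{\bf The measure and the instanton number}
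Let $G$ be the split adjoint group over $\F$ with cocharacter lattice $P$ and coroots $R$. Its roots are the $\al^\vee$. Let $\g$ be its Lie algebra and $U^\pm$ its standard maximal unipotent subgroups. For a branch $C$ and $b\in P_+$, set
\[
\Gr_C^b=G(\hA)\,\varpi^b\,G(\hA)/G(\hA).
\]
A point $\xi\in\Gr^b_C$ gives a lattice $V_\xi=\Ad(\xi)\g(\hA)$ and an increasing filtration of $\g(K)$:
\[
\g_j(\xi)=\bigl(\varpi^{-j}V_\xi\cap\g(\hA)\bigr)\bmod\varpi,\qquad j\in\Z.
\]
For $\xi=\varpi^b$, the space $\g_j$ is the sum of the weight spaces on which $b$ has weight at most $j$. Let $\Fl_b$ be the variety of conjugates of the parabolic subgroup with Lie algebra $\g_0(\varpi^b)$. There is a $G(\hA)$-equivariant projection $\Gr_C^b\to\Fl_b(K)$. Its fibers are the orbits of the kernel of $G(\hA)\to G(K)$.

\smallskip
{\sf The measure.} This kernel has a congruence filtration with quotients $\varpi^j\g(K)$, $j\ge1$. The stabilizer of $\xi$ in it has quotients $\varpi^j\g_j(\xi)$. We normalize the invariant measure on the fiber through $\xi$ by giving volume $1$ to the image of $\varpi^j\g(O)$ in $\varpi^j\bigl(\g(K)/\g_j(\xi)\bigr)$, for each $j\ge1$. On $\Fl_b(K)$ we take the $G(O)$-invariant measure of mass $\Pi_b$. Together they define the measure $\mu$ on $\Gr_C^b$.

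A {\em colored curve\,} $\bC=\bigcup_iC_i^{b_i}$ is a finite set of distinct branches $C_i=\{\varpi_i=0\}$ with weights $b_i\in P_+$. Put $\varpi=\prod\varpi_i$ and $\Gr_\bC=\prod\Gr_{C_i}^{b_i}$, with the product measure.

A point $\xi=(\xi_i)$ of $\Gr_\bC$ defines a $G$-bundle on the punctured spectrum of $A$, trivialized off the curve \cite{BL}. On a regular surface, $G$-bundles extend uniquely across closed points \cite[Theorem 6.13]{CS}. They are trivial on $\Spec A$ by Lang's theorem and Hensel's lemma. So all the $\xi_i$ are represented by a single element
\[
g_\xi\in G(A[1/\varpi]),\quad\text{unique up to right multiplication by }G(A).
\]

\smallskip
{\sf The instanton number.} For large $n$, consider
\[
M_\xi=\bigoplus_iV_{\xi_i}/\varpi_i^n\g(\hA_i)\ \supset\
\Lambda_\xi=\Ad(g_\xi)\g(A)/\varpi^n\g(A).
\]
The group $M_\xi$ is locally compact, and $\Lambda_\xi$ is a compact open subgroup. The $i$th summand of $M_\xi$ is filtered with quotients $\varpi_i^j\g_j(\xi_i)$, $j<n$. Let $\vol$ be the Haar measure on $M_\xi$ obtained by giving volume $1$ to the lattices $\varpi_i^j\bigl(\g_j(\xi_i)\cap\g(O_i)\bigr)$ in these quotients. We write $\Lambda_1\subset M_1$ for the same construction with all $b_i=0$. Define $c(\xi)\in\frac1{2h}\Z$ by
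\begin{equation}\label{defc}
\vol(\Lambda_\xi)/\vol(\Lambda_1)=t^{\,2h\,c(\xi)}.
\end{equation}
This does not depend on $n$. Both $c$ and $\mu$ are $G(A)$-invariant. The $G(A)$-orbits in $\Gr_\bC$ are compact and open, so the integrals below are sums over these orbits. We set
\[
dm(\xi)=(qt^h)^{c(\xi)}d\mu(\xi),\qquad Z(\bC)=\int_{\Gr_\bC}dm(\xi).
\]

\smallskip
{\sf Restriction to an axis.} For $g\in G(K)$, define $\iw(g)\in P$ by the Iwasawa decomposition $g\in G(O)z^{\iw(g)}U^-(K)$. The {\em spherical function\,} is
\begin{equation}\label{sph}
\Phi(g)=\int_{G(O)}X_{\iw(g\kappa)}\,t^{(\rv,\,\iw(g\kappa))}\,d\kappa,
\end{equation}
where $d\kappa$ has mass $1$. It depends only on the double coset $G(O)z^\la G(O)$ containing $g$. We call $\la\in P_+$ the {\em type\,} of $g$ and write $\Phi(g)=\Phi_\la$. By \cite{Mac},
\begin{equation}\label{HL}
\Phi_\la\in\cS,\qquad \Phi_\la[0]=1,\qquad
\Phi_\la=\frac{t^{(\rv,\la)}}{\Pi_\la}\bigl(m_\la+\text{lower terms}\bigr).
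\end{equation}
The Satake isomorphism identifies the spherical Hecke algebra with $\cS$. It sends the probability measure on the double coset of $z^\la$ to $\Phi_\la$.

An {\em axis\,} for $\bC$ is a smooth branch $D$ different from all $C_i$. Then $g_\xi$ restricts to an element $g_\xi|_D$ of $G(K_D)$, where $K_D$ is the field of $D$. We set
\[
F(\bC,D)=\int_{\Gr_\bC}\Phi(g_\xi|_D)\,dm(\xi).
\]
The poles of $\Ad(g_\xi)$ are bounded, so $g_\xi|_D$ has only finitely many possible types. Note that $F(\bC,D)[0]=Z(\bC)$.

\subsection{\bf Main theorems}
Let $\Sigma\to\Spec A$ be the blow-up of the origin, with exceptional curve $E$. The strict transform of $\bC$ meets $E$ at finitely many $\F$-points $p$. Its germs $\bC_p$ are colored curves for the completed local rings $A_p$ of $\Sigma$, and $E$ is an axis for each of them.

\begin{theorem}\label{RULES}
Let $\bC=\bigcup C_i^{b_i}$ be a colored curve and $D$ an axis for it.

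(i) {\sf Convergence.} The function $c$ is bounded below, and its level sets have finite measure. Thus $Z(\bC)$ is a Laurent series and $F(\bC,D)\in\cS$.

(ii) {\sf Macdonald polynomials.} If $C$ is a smooth branch transversal to $D$, then
\[
F(C^b,D)=\hP_b=t^{(\rv,b)}P_b(X;q,t).
\]

(iii) {\sf Adding the axis.} For every $b\in P_+$,
\[
Z(\bC\cup D^b)=\langle F(\bC,D),\hP_b\rangle.
\]

(iv) {\sf Blowing up.} Let $e_i$ be the multiplicity of $C_i$. If $D$ is tangent to none of the $C_i$, then
\[
F(\bC,D)=\prod_i\theta_{b_i}^{\,e_i^2}\cdot\dot\tau_-\Bigl(\prod_pF(\bC_p,E)\Bigr).
\]
\end{theorem}

\begin{maintheorem}\label{MAIN}
Let $C$ be a branch over $\F$ with Newton pairs $(\rr_i,\sa_i)$, $1\le i\le\ell$, and let $t=1/|\F|$. For every $R$ and every $b\in P_+$,
\begin{equation}\label{main}
\int_{\Gr_C^b}(qt^h)^{c(\xi)}\,d\mu(\xi)
=\theta_b^{\,\mathsf a_\ell\rr_\ell}\;\hP_b[0]\;\JD_{\vec\rr,\vec\sa}(b;q,t).
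\end{equation}
The factor $\hP_b[0]$ is the value of the same integral for a smooth branch.
\end{maintheorem}

{\sf Comments.} In particular, the measures of the level sets of $c$ depend on $C$ only through its Newton pairs. In the other direction, the right-hand side of (\ref{main}) has nonnegative $q$-coefficients whenever $1/t$ is a prime power. If $b$ is minuscule, then $\Gr_C^b=\Fl_b(O)$ is compact. In this case $\theta_b^{\mathsf a_\ell\rr_\ell}\JD$ is the expectation of $(qt^h)^c$ for a random arc in $\Fl_b$.

\section{\sc Examples}

This section is not used in the proofs.

\subsection{\bf A Rogers polynomial}
Let $R=A_1$ and $b=2\omega_1$, so that $h=2$ and $\Pi_b=1+t$. Let $C$ be smooth. Each fiber of $\Gr_C^b\to\mathbb P^1(K)$ is a line with a coordinate $\zeta\in K$, and $c=\max(0,-v(\zeta))$. The restriction to a transversal axis has type $b$ if $\zeta\in O$, and type $0$ otherwise. Since $\Phi_b=t(m_b+1-t)/(1+t)$, we get
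\begin{align*}
F(C^b,D)&=t(m_b+1-t)+(1+t)(1-t)\sum_{j\ge1}(qt)^j\\
&=t\Bigl(m_b+\frac{(1+q)(1-t)}{1-qt}\Bigr)=t\,P_b.
\end{align*}

\subsection{\bf The trefoil}
Let $A/\varpi=\F[[z^2,z^3]]$ and let $b$ be minuscule. The $G(A)$-orbit of an arc in $\Fl_b$ is then determined by its velocity at $z=0$.

\smallskip
{\sf Type $A_1$.} Consider the lattices induced by $\Lambda_\xi$ in $\g_{-1}(\xi)$ and $\g_0(\xi)$. For zero velocity, their colengths in $\g_j(\xi)\cap\g(O)$ are $1$ and $2$, and $c=0$. For nonzero velocity, they are $4$ and $3$, so that $2hc=4$ and $c=1$. Hence
\[
Z(C^{\omega_1})/\Pi_{\omega_1}=t+(1-t)\,qt^2=t\,(1+qt-qt^2).
\]
The last factor is the DAHA-Jones polynomial of the trefoil \cite{C2}. At $t=q$ the whole expression is the Jones polynomial $q+q^3-q^4$.

\smallskip
{\sf Type $E_6$.} For $b=\omega_1$, the velocity lies in the $16$-dimensional half-spin representation of type $D_5$. Put $Q=|\F|$. There are $N_1=(Q^8-1)(Q^3+1)$ nonzero pure spinors, and $N_2=(Q^8-1)(Q^8-Q^3)$ spinors that are not pure. Here $h=12$, and
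\begin{multline*}
1+N_1\,qt^{12}+N_2\,(qt^{12})^2\\
=1+q\,(t+t^4-t^9-t^{12})+q^2\,(t^8-t^{13}-t^{16}+t^{21}).
\end{multline*}
This is the normalized DAHA-Jones polynomial of the trefoil for $(E_6,\omega_1)$; see \cite{EG}.

\section{\sc The proofs}

\subsection{\bf Two changes of variables}

\begin{lemma}\label{CHANGE}
(i) Let $C^b$ be one of the branches of a colored curve, with equation $\varpi$. Let $u\in\hA^\times$ have residue of valuation $k$. If $u\varpi$ is used instead of $\varpi$ to normalize $\mu$ and $\vol$, then $dm$ is multiplied by $\theta_b^k$.

(ii) Let $g\in G(\hA)$ have residue $\bar g\in G(K)$. Suppose that $\xi\in\Gr_C^b$ has the same image in $\Fl_b(K)$ as the translate of $\varpi^b$ by $\kappa\in G(O)$. Put $\la=\iw(\bar g\kappa)$. Then $g\colon M_\xi\to M_{g\xi}$ multiplies volumes by $t^{-2h(b,\la)}$, and $d\mu(g\xi)=t^{h(b,\la)}d\mu(\xi)$.
\end{lemma}

\begin{proof}
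Put $n_\al=(\al^\vee,b)$. All the sums below are evaluated by (\ref{killing}).

(i) The measure on a quotient of degree $j$ and dimension $d$ is multiplied by $t^{-kjd}$. We have
\begin{gather*}
\sum_{j\ge1}j\dim(\g/\g_j)=\sum_{\al>0}\binom{n_\al}2=\tfrac12h(b,b)-(\rv,b),\\
\sum_{j<n}j\dim\g_j-\sum_{0\le j<n}j\dim\g=-\sum_{\al\in R}\binom{n_\al}2=-h(b,b).
\end{gather*}
So $\mu$ is multiplied by $t^{k(\rv,b)-kh(b,b)/2}$, while $c$ increases by $k(b,b)/2$.

(ii) On all the quotients used in the normalizations, $g$ acts through $\bar g$. The tangent space of $\Fl_b$ is $\g/\g_0$. Elements of $G(O)$ preserve our lattices, and $U^-(K)$ acts unipotently on $\g_j(\varpi^b)$ and $\g/\g_j(\varpi^b)$. So only $z^\la$ contributes. The exponent of $t$ for $\vol$ is $\sum_{\al\in R}(n-n_\al)(\al^\vee,\la)=-2h(b,\la)$. For $\mu$ it is $\sum_{\al>0}n_\al(\al^\vee,\la)=h(b,\la)$.
\end{proof}

\subsection{\bf Smooth branches}

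\begin{proposition}\label{SMOOTH}
If $C$ is smooth, then $c\ge0$ on $\Gr_C^b$, its level sets have finite measure, and $Z(C^b)=\hP_b[0]$.
\end{proposition}

\begin{proof}
Take $C=\{y=0\}$. Then $O=\F[[x]]$, $\hA=K[[y]]$ and $A[1/y]=O((y))$. Let $u_\al$ parametrize the root subgroup of $\al^\vee$. Call $(\al,j)\in R\times\Z$ positive if $j>0$, or if $j=0$ and $\al>0$. Let $I\subset G(\hA)$ be the preimage of $U^+(K)$. For $\la\in P$, the orbit $Iy^\la$ in the affine Grassmannian is parametrized by the product of the groups $u_\al(Ky^j)$ over the set
\[
S(\la)=\{(\al,j)\text{ positive}:\ j<(\al^\vee,\la)\}.
\]
Give this orbit the $I$-invariant measure for which the points with coordinates in $O$ have volume $1$.

A Chevalley basis times the powers of $y$ gives coordinates on $\g(K((y)))$. Place $V_{y^\la}$ between two $I$-stable coordinate lattices. Let $\epsilon_\la$ be the wedge of its basis vectors in the exterior algebra of their quotient, which we equip with the maximum norm. For $u\in I$, define $c_\la(uy^\la)\ge0$ by $\|u\epsilon_\la\|=t^{-2hc_\la(uy^\la)}$. This is independent of the choices. Let $J(\la)$ be the integral of $(qt^h)^{c_\la}$ over $Iy^\la$.

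Let $\rho_\la$ be the half-sum of those $\al^\vee$ for which $(\al,\la)>0$, or $(\al,\la)=0$ and $\al>0$. By (\ref{killing}),
\begin{equation}\label{sumS}
\textstyle\sum_{(\al,j)\in S(\la)}\al^\vee=h\la+\rv-\rho_\la.
\end{equation}
We claim that
\begin{equation}\label{GK}
J(\la)=\prod_{(\al,j)\in S(\la)}\frac{1-tw_{\al,j}}{1-w_{\al,j}},\qquad
w_{\al,j}=q^{\nu_\al((\al^\vee,\la)-j)}\,t^{(\rho_\la,\al)}.
\end{equation}

This is clear if $S(\la)$ is empty. The simple affine pairs $(\beta,i)$ are $(\beta,0)$ for simple $\beta$, and $(-\vartheta,1)$. They satisfy $(\rv,\beta)=1-hi$ and $\nu_\beta i=i$. Every nonempty set $S(\la')$ contains such a pair. Then $\la'=\la+d\beta$ is the reflection of a weight $\la$ with $d=i-(\beta^\vee,\la)>0$, and $S(\la')$ consists of $(\beta,i)$ and the reflection of $S(\la)$. Formula (\ref{sumS}) gives $\rho_{\la'}=s_\beta\rho_\la$. By induction, it therefore suffices to prove that
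\begin{equation}\label{step}
J(\la')=\frac{1-tw}{1-w}\,J(\la),\qquad w=q^{\nu_\beta d}\,t^{-(\rho_\la,\beta)}.
\end{equation}

We use the group $SL_2$ attached to $(\beta,i)$, and choose the two coordinate lattices to be stable under it. The points of $Iy^{\la'}$ are uniquely of the form
$\left(\begin{smallmatrix}\zeta&-1\\1&0\end{smallmatrix}\right)\xi$
with $\zeta\in K$ and $\xi\in Iy^\la$, and the measure is the product measure. The group $SL_2(O)$ preserves norms. So the region $\zeta\in O$ contributes $J(\la)$.

The region $v(\zeta)=-k<0$ has measure $(1-t)t^{-k}$. There we write
\[
\begin{pmatrix}\zeta&-1\\1&0\end{pmatrix}=
\begin{pmatrix}1&0\\\zeta^{-1}&1\end{pmatrix}
\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix}
\begin{pmatrix}1&-\zeta^{-1}\\0&1\end{pmatrix}.
\]
The first factor preserves norms, and the last one lies in $I$. The middle factor is $\zeta^\beta$, and it multiplies $\epsilon_\la$ by a power $\zeta^{n(\la)}$. Here $n(\la')=-n(\la)$, and $n(\la)-n(\la')=2h(d\beta,\beta)$ by (\ref{killing}). So $n(\la)=2h\nu_\beta d$, which gives a factor $(qt^h)^{k\nu_\beta d}$. The substitution $\xi\mapsto\zeta^\beta\xi$ in $Iy^\la$ gives a further factor $t^{ka}$, where by (\ref{sumS})
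\[
a=(h\la+\rv-\rho_\la,\beta)=1-h\nu_\beta d-(\rho_\la,\beta).
\]
Altogether, this region contributes $(1-t)w^kJ(\la)$. Summing over $k$ proves (\ref{step}), and hence (\ref{GK}).

Now take $\la=w_0(b)$. Then $Iy^\la$ is a fiber of $\Gr_C^b\to\Fl_b(K)$, with the measure used in $\mu$. Its points are $\xi=uy^\la$ with $u\equiv1\bmod y$. Such $u$ preserves $\vol$, so a lattice in $M_\xi$ with Pl\"ucker vector $u\epsilon_\la$ has volume $1$. The lattice $\Lambda_\xi$ consists of all vectors of $M_\xi$ with coordinates in $O$, so its Pl\"ucker vector has norm $1$. Since $\vol(\Lambda_1)=1$, we get $c=c_\la$ on this fiber.

The group $G(A)$ permutes the fibers transitively, so $Z(C^b)=\Pi_bJ(\la)$. Some element of $W$ takes $(\la,\rho_\la)$ to $(b,\rv)$. Therefore (\ref{GK}) gives exactly the product (\ref{eval}).
\end{proof}

\subsection{\bf Bundles on the blow-up}
Let $\bC$ be a nonempty colored curve with strict transform $\widetilde C\subset\Sigma$. Then $\Gr_\bC=\prod_p\Gr_{\bC_p}$. A point $\xi=(\xi_p)$ defines a $G$-bundle $\cE_\xi$ on $\Sigma$, trivialized off $\widetilde C$. Near $p$ it is given by $g_p=g_{\xi_p}$.

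For a vector bundle $\cL$ on $\Sigma$, we use Wahl's local Euler characteristic \cite{Wa}:
\[
\chi(\cL)=\dim\frac{H^0(\Sigma\setminus E,\cL)}{H^0(\Sigma,\cL)}+\dim H^1(\Sigma,\cL).
\]

\begin{lemma}\label{CHARGE}
One has
\[
dm(\xi)=\prod_i\theta_{b_i}^{\,e_i^2}\cdot(qt^h)^{-\chi(\ad\cE_\xi)/2h}\prod_pdm(\xi_p).
\]
\end{lemma}

\begin{proof}
Put $\cL=\ad\cE_\xi$, and let $\cN=\g\otimes\cO(-n\widetilde C)\subset\cL$. The quotient $\cL/\cN$ has affine support, and its sections form the subgroup $\Lambda'_\xi=\bigoplus_p\Lambda_{\xi_p}$ of $M_\xi$. Also,
\[
\Lambda_\xi=H^0(\Sigma\setminus E,\cL)/H^0(\Sigma\setminus E,\cN).
\]
Both groups contain $H^0(\Sigma,\cL)/H^0(\Sigma,\cN)$. Its codimension in $\Lambda'_\xi$ is $\dim H^1(\cN)-\dim H^1(\cL)$. Its codimension in $\Lambda_\xi$ is the difference of the first terms of $\chi(\cL)$ and $\chi(\cN)$. Hence
\[
\vol(\Lambda_\xi)/\vol(\Lambda'_\xi)=t^{\chi(\cN)-\chi(\cL)}.
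\]
The same holds for the trivial modification, where $\chi(\cL)=0$. So $c(\xi)=\sum_pc(\xi_p)-\chi(\cL)/2h$, provided that the $\varpi_i$ are used in all normalizations.

Now $\varpi_i$ is the equation of the strict transform of $C_i$ times the $e_i$th power of an equation of $E$. This power has valuation $e_i^2$ on $C_i$. It remains to apply Lemma \ref{CHANGE}(i).
\end{proof}

{\sf Random extensions.} Let $E_n\subset\Sigma$ be defined by the $n$th power of the ideal of $E$. Let $\cF$ be a $G$-bundle on $E\cong\mathbb P^1$. Given an extension of $\cF$ to $E_n$, its further extensions to $E_{n+1}$ form a torsor under the finite group $H^1(E,\ad\cF\otimes\cO(n))$. This group vanishes for large $n$. By Grothendieck's existence theorem, only finitely many isomorphism classes of $G$-bundles on $\Sigma$ restrict to $\cF$.

Starting from $\cF$, choose the extension uniformly at each step. This defines a probability measure $\pi_\cF$ on these classes. The next lemma is the reason why a blow-down sees only the restriction to $E$.

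\begin{lemma}\label{EQUI}
Fix $\xi$, and let $\kappa$ be a Haar-random element of $\prod_pG(A_p)$.

(i) Given that $\cE_{\kappa\xi}|_E\cong\cF$, the class of $\cE_{\kappa\xi}$ has law $\pi_\cF$.

(ii) The law of the class of $\cE_{\kappa\xi}|_E$ is the image of $\prod_p\Phi(g_p|_E)$ under a linear map from $\cS$ to finitely supported measures. This map does not depend on $\bC$ or $\xi$.
\end{lemma}

\begin{proof}
(i) The bundle $\cE_{\kappa\xi}|_{E_n}$ is glued from trivial bundles on the complement of the points $p$ and on their formal neighborhoods. The gluing functions are the $\kappa_pg_p$. Fix $\kappa$ on $E_n$, where $n\ge1$. Its restriction to $E_{n+1}$ is then uniformly distributed in a torsor under $\bigoplus_p\g(O_p)$. Here $O_p$ is the completed local ring of $E$ at $p$, and we trivialize $\cO(n)$ near $p$. Translation in this torsor changes the extension of $\cE_{\kappa\xi}|_{E_n}$ by the \v Cech class map
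\[
\bigoplus_p\g(O_p)\longrightarrow H^1(E,\ad\cF\otimes\cO(n))
=\frac{\bigoplus_p\g(K_p)}{\Gamma+\bigoplus_p\Ad(\kappa_pg_p|_E)\,\g(O_p)}.
\]
Here $K_p$ is the fraction field of $O_p$, and $\Gamma$ is the space of sections of $\g\otimes\cO(n)$ away from the points $p$.

Since $H^1(E,\cO(n))=0$, we have $\Gamma+\bigoplus_p\g(O_p)=\bigoplus_p\g(K_p)$. So the \v Cech class map is surjective. The extension to $E_{n+1}$ is therefore uniformly distributed, whatever the value of $\kappa$ on $E_n$. This is the definition of $\pi_\cF$.

(ii) The bundle $\cE_{\kappa\xi}|_E$ is obtained from the trivial one by independent uniform Hecke modifications at the points $p$, whose types are those of $g_p|_E$. Every $G$-bundle on $\mathbb P^1_\F$ is induced from $\cO(1)$ by a cocharacter \cite{Ha}. So $PGL_2(\F)$ acts trivially on their isomorphism classes. It follows that the spherical Hecke algebras at all $\F$-points act in the same way on measures on these classes. Our law is thus obtained by applying the product of the corresponding Hecke operators, at one fixed point, to the trivial bundle. The Satake transform of this product is $\prod_p\Phi(g_p|_E)$.
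\end{proof}

{\sf Proof of Theorem \ref{RULES}(i).} The elements $g_p|_E$ have finitely many possible types. So the bundles $\cE_\xi|_E$, and then the bundles $\cE_\xi$, lie in finitely many classes. Hence $\chi(\ad\cE_\xi)$ is bounded. By Lemma \ref{CHARGE}, the claim for the germs $\bC_p$ implies it for $\bC$. After finitely many blow-ups every germ is smooth, and Proposition \ref{SMOOTH} applies. \hfill$\square$

\begin{proposition}\label{LINEAR}
For a smooth branch $D$, there is a linear operator $N$ in $\cS$ such that
\[
F(\bC,D)=\prod_i\theta_{b_i}^{\,e_i^2}\cdot N\Bigl(\prod_pF(\bC_p,E)\Bigr)
\]
for every colored curve $\bC$ with no branch tangent to $D$.
\end{proposition}

\begin{proof}
Let $\widetilde D\cong D$ be the strict transform of $D$. For a $G$-bundle $\cE$ on $\Sigma$, let $\overline\cE$ be the extension of $\cE|_{\Sigma\setminus E}$ to $\Spec A$. The bundles $\cE|_{\widetilde D}$ and $\overline\cE|_D$ are identified at the generic point. Let $\la$ be the position of the second relative to the first, and put
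\[
\Psi(\cE)=(qt^h)^{-\chi(\ad\cE)/2h}\,\Phi_\la.
\]
This depends only on the isomorphism class of $\cE$.

The curve $\widetilde D$ misses $\widetilde C$, so $\cE_\xi$ is trivialized along it. Thus for $\cE=\cE_\xi$ the weight $\la$ is the type of $g_\xi|_D$. By Lemma \ref{CHARGE},
\[
F(\bC,D)=\prod_i\theta_{b_i}^{\,e_i^2}\int\Psi(\cE_\xi)\prod_pdm(\xi_p).
\]
The measure here is invariant under $\prod_pG(A_p)$. So we may replace $\Psi(\cE_\xi)$ by the mean of $\Psi(\cE_{\kappa\xi})$ over $\kappa$. By Lemma \ref{EQUI}, this mean is $N\bigl(\prod_p\Phi(g_p|_E)\bigr)$, where $N$ is the linear map from Lemma \ref{EQUI}(ii) followed by $\cF\mapsto\int\Psi\,d\pi_\cF$. Integrating over the $\xi_p$ completes the proof.
\end{proof}

\subsection{\bf Duality}

\begin{proposition}\label{AXIS}
If $D$ is an axis for $\bC$ and $b\in P_+$, then
\[
Z(\bC\cup D^b)=F(\bC,D)[b]\cdot Z(D^b).
\]
\end{proposition}

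\begin{proof}
Take $D=\{y=0\}$. Fix $\xi\in\Gr_\bC$ and put $g=g_\xi$. This element is regular at the generic point of $D$, so it acts on $\Gr_D^b$. We write the variable point of $\Gr_D^b$ as $g\eta$. The pair $(\xi,g\eta)$ is then represented by $gg_\eta$. Projection to the summand of $D$ gives an exact sequence
\[
0\to y^n\Lambda_\xi\to\Lambda_{(\xi,g\eta)}\to g\Lambda_\eta\to0.
\]
There is a similar sequence for the trivial modifications. The modules $M_\xi$ and $M_1$ have the same length $n\dim\g$ at each branch, so $y^n$ scales their volumes by the same factor.

Let $\kappa\in G(O_D)$ represent the image of $\eta$ in $\Fl_b(K_D)$, and put $\la=\iw(g|_D\,\kappa)$. Lemma \ref{CHANGE}(ii) gives
\[
c(\xi,g\eta)=c(\xi)+c(\eta)-(b,\la),\qquad d\mu(g\eta)=t^{h(b,\la)}d\mu(\eta).
\]
The powers of $t$ involving $\la$ cancel, and we obtain
\[
dm(\xi,g\eta)=q^{-(b,\la)}\,dm(\xi)\,dm(\eta).
\]
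Since $D$ is smooth, $G(A)$ surjects onto $G(O_D)$. So the image of $dm(\eta)$ in $\Fl_b(K_D)$ is $G(O_D)$-invariant, with mass $Z(D^b)$. By (\ref{sph}), the mean of $q^{-(b,\la)}$ over $\kappa$ is $\Phi(g|_D)[b]$. It remains to integrate over $\xi$.
\end{proof}

{\sf Proof of Theorem \ref{RULES}(ii)--(iv).} Part (iii) follows from Propositions \ref{SMOOTH} and \ref{AXIS} and formula (\ref{pairing}).

For (ii), take $C=\{y=0\}$ and $D=\{x=0\}$, and put $F_b=F(C^b,D)$. The element $g_\xi\in G(\F[[x]]((y)))$ defines an arc in the affine Grassmannian of $G$. Its generic point has type $b$, and its center is $g_\xi|_D$. So the center has type $\la\le b$. Equality means that the whole arc lies in the orbit of $y^b$, i.e.\ that $\xi\in G(A)y^b$. This set has measure $\Pi_b$, and $c=0$ on it. By (\ref{HL}), the difference $\Delta=F_b-\hP_b$ is a linear combination of the $m_\la$ with $\la<b$.

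Now compute $Z(C^b\cup D^\la)$ by Proposition \ref{AXIS}, using each of the two branches as the axis. With Proposition \ref{SMOOTH}, this gives
\[
F_b[\la]\,\hP_\la[0]=F_\la[b]\,\hP_b[0].
\]
By induction, $F_\la=\hP_\la$ for all dominant $\la<b$. Comparing with (\ref{dual}), we find that $\Delta[\la]=0$ for these $\la$.

Consider the square matrix $(m_\la[\la'])$, indexed by the dominant weights $\la,\la'<b$. Its entries have order exactly $-(\la,\la')$ in $q$. For any nontrivial permutation $\pi$ of these weights, $\sum(\la,\pi\la)<\sum(\la,\la)$. So the diagonal term of the determinant has strictly smaller order than all the others, and the matrix is invertible. Hence $\Delta=0$.

For (iv), apply Proposition \ref{LINEAR} to a smooth branch transversal to $D$. Its strict transform is transversal to $E$, so (ii) gives $\hP_b=\theta_bN(\hP_b)$ for all $b$. By (\ref{taudot}), $N=\dot\tau_-$. \hfill$\square$

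\subsection{\bf Proof of the Main Theorem}
Let $D_x=\{x=0\}$ and $D_y=\{y=0\}$. Suppose that $v(x)=\rr d$ and $v(y)=\sa d$ on $C$, with $\rr,\sa$ coprime. Let $C_1,E_1$ be as in Section \ref{sec:newton}, and put $f=F(C_1^b,E_1)$. We claim that for every $\la\in P_+$,
\begin{equation}\label{euclid}
F(C^b\cup D_y^\la,\,D_x)=\theta_b^{\,\rr\sa d^2}\,f_{\rr,\sa}(\hP_\la).
\end{equation}
We argue by induction on $\rr+\sa$, using Theorem \ref{RULES} and Lemma \ref{DAHA}.

\smallskip
{\sf The case $\rr=\sa=1$.} One blow-up separates $C$, $D_x$ and $D_y$, and $E=E_1$. By Parts (ii) and (iv), the left-hand side of (\ref{euclid}) is
\[
\theta_b^{d^2}\theta_\la\,\dot\tau_-(f\hP_\la)
=\theta_b^{d^2}\,\dot\tau_-f\dot\tau_-^{-1}(\hP_\la)
=\theta_b^{d^2}f_{1,1}(\hP_\la).
\]

{\sf The case $\rr<\sa$.} Here $C$ has multiplicity $\rr d$ and is tangent to $D_y$. After one blow-up, we have the same configuration for the coordinates $(x,y/x)$ and the pair $(\rr,\sa-\rr)$, with $E$ in place of $D_x$. By Part (iv) and induction, the left-hand side is
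\[
\theta_b^{\,\rr^2d^2}\,\theta_\la\;\theta_b^{\,\rr(\sa-\rr)d^2}\,\dot\tau_-f_{\rr,\sa-\rr}(\hP_\la)
=\theta_b^{\,\rr\sa d^2}f_{\rr,\sa}(\hP_\la).
\]

{\sf The case $\rr>\sa$.} The previous case applies with $x$ and $y$ exchanged. Using Part (iii) twice, we get for every $\la'\in P_+$:
\begin{align*}
\langle F(C^b\cup D_y^\la,D_x),\hP_{\la'}\rangle
&=Z(C^b\cup D_y^\la\cup D_x^{\la'})
=\langle F(C^b\cup D_x^{\la'},D_y),\hP_\la\rangle\\
&=\theta_b^{\,\rr\sa d^2}\langle f_{\sa,\rr}(\hP_{\la'}),\hP_\la\rangle
=\theta_b^{\,\rr\sa d^2}\langle f_{\rr,\sa}(\hP_\la),\hP_{\la'}\rangle.
\end{align*}
The form is nondegenerate, so (\ref{euclid}) follows.

\smallskip
Now take $\la=0$. A branch of color $0$ does not affect the integrals. Put $C_0=C$ and $E_0=D_x$, and let $C_i,E_i$ be the successive transforms from Section \ref{sec:newton}. Then (\ref{euclid}) gives
\[
F(C_{i-1}^b,E_{i-1})=\theta_b^{\,\rr_i\sa_id_i^2}\,F(C_i^b,E_i)_{\rr_i,\sa_i}(1),
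\qquad 1\le i\le\ell.
\]
Since $d_\ell=1$, the branch $C_\ell$ is smooth and transversal to $E_\ell$. So $F(C_\ell^b,E_\ell)=\hP_b$. This is the recursion (\ref{JD}), and by (\ref{framing})
\[
F(C^b,D_x)=\theta_b^{\,\mathsf a_\ell\rr_\ell}\,\hP_b[0]\,f^{(0)}.
\]
Evaluating at $q^{-\rho_k}$ gives (\ref{main}). \hfill$\square$

\section{\sc Further aspects}

\subsection{\bf Quantum group invariants}
Let $R$ be simply-laced. At $t=q$, the polynomial $P_b$ is the character of the irreducible representation $L_b$ of highest weight $b$. Consider the Reshetikhin-Turaev invariants of framed links for the quantum group of $R$, and extend colors linearly to $\cS$. We choose the quantum parameter so that a positive kink of color $b$ contributes $\theta_b^{-1}$. The unknot of color $f$ then has invariant $f[0]$. Let $\mathcal J_b(q)$ be the invariant of the $0$-framed algebraic knot with Newton pairs $(\rr_i,\sa_i)$, colored by $L_b$.

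\begin{corollary}\label{RT}
For a branch $C$ over $\F$ with these Newton pairs and $t=1/|\F|$,
\[
\int_{\Gr_C^b}t^{(h+1)c(\xi)}\,d\mu(\xi)=t^{(\rv,b)}\,\mathcal J_b(t).
\]
\end{corollary}

\begin{proof}
By (\ref{eval}) and the polynomiality of $\JD$, the series (\ref{main}) converges at $q=t$. So it suffices to check that $P_b[0]\,\JD$, specialized at $t=q$, is the invariant of our knot with framing $\mathsf a_\ell\rr_\ell$. This was expected in \cite{CD}; see \cite{MS} for type $A$. We regard $q=t$ as a variable; Lemma \ref{DAHA} remains valid.

A colored framed braid acts on a tensor product $L$ of representations. Its closure in the solid torus has a class in $\cS$, in which the coefficient of $P_\la$ is the trace of the braid on $\Hom(L_\la,L)$. Taking a satellite with this pattern amounts to coloring the companion by this class; see \cite{RJ}.

Let $f^\circ_{\rr,\sa}(f')$ be the class of the following link: the core with color $f'$, and the $(\rr,\sa)$-curve on the boundary torus with color $f$, framed by this torus. Then $f^\circ_{1,0}$ is multiplication by $f$. A full twist of the solid torus acts on classes by $\dot\tau_-$, which gives the first relation in (\ref{rel}) for $f^\circ$.

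Twisting two parallel cores shows that the Hopf link with colors $\dot\tau_-f$ and $\dot\tau_-f'$ has invariant $\dot\tau_-(ff')[0]$. By (\ref{rel}) for $f_{1,1}$, this equals $\langle\dot\tau_-f,\dot\tau_-f'\rangle$. So $\langle\,,\rangle$ is the Hopf link pairing. Exchanging the two solid tori of $S^3$ now gives the second relation in (\ref{rel}) for $f^\circ$.

By the Euclidean algorithm, $f^\circ_{\rr,\sa}=f_{\rr,\sa}$ for all coprime positive $\rr,\sa$. Thus (\ref{JD}) computes the iterated cable, each step being taken in the framing of the previous torus, as required.
\end{proof}

\subsection{\bf Concluding remarks}
For $R=A_{N-1}$, the DAHA-Jones polynomial is the value of the DAHA superpolynomial at $a=-t^N$, up to a monomial \cite{CD}. So the integrals for the groups $PGL_N$ determine the superpolynomials of algebraic knots for {\em all\,} Young diagrams, and only the reduced curve is needed.

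Two limitations should be stated. When $R$ is not simply-laced, split groups give only the case $t_{\rm sht}=t_{\rm lng}$, and we have no model for two independent parameters. Also, our theorems concern volumes over finite fields. They do not address the parts of the Connection Conjecture of \cite{CD} on individual Betti numbers or on Khovanov-Rozansky homology.

\end{document}
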